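\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\br}{\mathbf r}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
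\newcommand{\fe}{\mathfrak e}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Generic Riemann solutions under large perturbations]{Time-asymptotic stability of generic Riemann solutions for heat-conductive gases under arbitrarily large perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time behavior of a heat-conductive gas whose far-field states are joined by a Riemann solution made of shocks, rarefaction waves and a contact discontinuity. The perturbation may have any finite energy, and the waves are weak in terms of this energy. We prove that every weak solution of the three-dimensional Navier--Stokes--Fourier system in $\R\times\T^2$ stays at bounded relative energy from the shifted planar composite wave and converges to it. The solution may be unbounded and may contain vacuum. The same conclusion holds for bounded, possibly discontinuous, entropy solutions of the one-dimensional heat-conductive ideal gas without viscosity. The proof uses no regularity of the solution and no local energy balance. It applies the weights of the $a$-contraction method to a coarse-grained perturbation, and it controls the remaining fluctuation by a large-amplitude form of the Kawashima--Shizuta estimate.
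\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a heat-conductive gas with density $\rho$, velocity $\bu$ and temperature $\theta$, governed by
\begin{equation}\label{NSF}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p=\dv\bS,\\
(\rho s)_t+\dv(\rho s\bu)=\dv(\kappa\nabla\log\theta)+\sigma .
\end{cases}
\end{equation}
The pressure $p$, the internal energy $e$ and the entropy $s$ are smooth functions of $(\rho,\theta)\in(0,\infty)^2$. They satisfy Gibbs' relation $\theta\,ds=de+p\,d(1/\rho)$, and $p_\rho>0$, $e_\theta>0$. For smooth flows the entropy production is
\begin{equation}\label{prod}
\sigma=\theta^{-1}\bS:\nabla\bu+\kappa|\nabla\log\theta|^2,
\end{equation}
and the third equation is equivalent to the conservation of energy. We treat two cases.

\smallskip
\noindent\textbf{(V) The viscous gas in three dimensions.} The domain is $\Omega=\R\times\T^2$, where $\T^2$ is any flat torus, with its measure normalized to one. The stress is $\bS=\mu(\theta)\bS_0(\nabla\bu)$, where $\bS_0(A)=A+A^T+b_0(\operatorname{tr}A)I$ and $b_0\ge-2/3$. The functions $p$, $\rho e$, $\rho s$ are continuous up to $\rho=0$, the coefficients $\mu(\theta)$, $\kappa(\theta)$ are smooth, and
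\begin{equation}\label{growth}
\begin{gathered}
1+p\simeq1+\rho e\simeq1+\rho^{5/3}+\theta^4,\qquad |\rho s|^{4/3}\lesssim1+\rho e,\qquad |p_\theta|\lesssim1+\rho+\theta^3,\\
\mu\simeq1+\theta,\qquad|\mu'|\lesssim1,\qquad\kappa\simeq1+\theta^3 .
\end{gathered}
\end{equation}
These are the growth conditions of the theory of weak solutions of Feireisl and Novotn\'y \cite{FN}, with the third law of thermodynamics.

\smallskip
\noindent\textbf{(I) The ideal gas without viscosity.} The domain is $\Omega=\R$. Here $\bS=0$, $\kappa>0$ is constant, $p=R\rho\theta$ and $e=R\theta/(\gamma-1)$ with $\gamma>1$. This is the Eulerian form of the system studied in \cite{GLWX}.

\smallskip
We denote the unbounded coordinate by $x$ and prescribe far-field states $(\rho_\pm,u_\pm e_1,\theta_\pm)$ as $x\to\pm\infty$. The question is whether the solution approaches, as $t\to\infty$, the viscous version of the Riemann solution that joins these states.

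For small smooth perturbations in one dimension the answer is known. Viscous shocks were treated in \cite{Go,MN85}, rarefaction waves in \cite{MN86}, and viscous contact waves in \cite{HXY,HLM}. Kang, Vasseur and Wang \cite{KVW23,KVW25} reached patterns containing both a shock and a rarefaction, using $a$-contraction with shifts. Guo, Li, Wu and Xu \cite{GLWX}, whose paper is our starting point, removed the viscosity. They proved that in case (I) a weak rarefaction--contact--shock pattern attracts the solutions that start close to it in $H^2$. Other dissipation mechanisms are treated in \cite{CE,HK,KMV}. In several dimensions, weak planar shocks and composite waves are stable under small smooth perturbations \cite{WW,Me}.

Much less is known for large perturbations once a shock is present. For the one-dimensional barotropic equations, Kang and Vasseur \cite{KV1,KV2} proved contraction around weak shocks for a class of density-dependent viscosities. Zhang and Zhao \cite{ZZ} proved asymptotic stability with constant viscosity, for shocks that are weak in terms of the perturbation, and announced an extension to the one-dimensional non-isentropic system. See also \cite{Ar} for one-dimensional barotropic shocks of arbitrary strength. Chen, Cheng, Vasseur and Wang \cite{CCVW} treated barotropic weak solutions in $\R\times\T$ in the inviscid limit, for data that become planar as the viscosity vanishes. We know of no result on the long-time stability of a shock under large perturbations in several dimensions, or without viscosity. In both settings global smooth solutions are not available for large data, so one has to work with weak solutions.

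In this paper we remove the smallness and the smoothness of the perturbation in both settings.

\subsection{Riemann problem for the inviscid system}

Write $\bu=(u,\bu_\perp)$ and
\[
U=(\rho,m,S)=(\rho,\rho u,\rho s),\quad f(U)=(m,\ mu+p,\ Su),\quad G=(0,\ \bS_{11},\ \kappa\,\partial_x\log\theta).
\]
In vacuum these quantities are understood as functions of $(\rho,u,\theta)$. Let $\langle\cdot\rangle$ be the average over $\T^2$ (the identity in case (I)), and let $e_S=(0,0,1)$. Then \eqref{NSF} gives
\begin{equation}\label{avg}
\langle U\rangle_t+\langle f(U)\rangle_x=\langle G\rangle_x+\langle\sigma\rangle e_S .
\end{equation}
The energy $E(U)=\frac12\rho u^2+\rho e$ is strictly convex in $U$. Put $W=\nabla E$ and $H=\nabla^2E$. The last two components of $W$ are $u$ and $\theta$, and $Hf'$ is symmetric. The relative energies are
\[
\eta(U|\bar U)=E(U)-E(\bar U)-W(\bar U)\cdot(U-\bar U),\qquad \fe(U|\bar U)=\eta(U|\bar U)+\tfrac12\rho|\bu_\perp|^2 .
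\]

The eigenvalues of $f'$ are $\lambda_1<\lambda_2=u<\lambda_3$. If $U_+$ is close to $U_-$ and the acoustic fields are genuinely nonlinear, the Riemann solution of the full Euler equations has three waves. A $1$-shock or $1$-rarefaction joins $U_-$ to a state $U_*$, a contact discontinuity joins $U_*$ to a state $U^*$, and a $3$-shock or $3$-rarefaction joins $U^*$ to $U_+$. After a Galilean transformation we have $u_*=u^*=0$. Let $\delta_1,\delta_2,\delta_3$ be the strengths of the waves, and let $\delta$ be an upper bound for their sum.

For a length $\ell>0$ we define the coarse-graining
\begin{equation}\label{coarse}
\tilde k=\varrho*\langle k\rangle,\qquad\varrho(x)=\frac1{2\ell}e^{-|x|/\ell},\qquad\text{so that}\quad \langle k\rangle-\tilde k=-\ell^2\tilde k_{xx}.
\end{equation}
The smoothed mass coordinate $y(t,x)$ is defined by $y_x=\tilde\rho$, $y_t=-\tilde m$, $y(0,0)=0$. The composite wave is
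\begin{equation}\label{ansatz}
\bar U=U^1+U^2+U^3-U_*-U^*,\qquad U^2(t,x)=\cC\big(t,y(t,x)-Z(t)\big).
\end{equation}
Here $\cC(t,z)$ is the self-similar viscous contact wave in the mass coordinate. For $i=1,3$, the wave $U^i$ is either a viscous shock shifted by $X_i(t)$, or a smooth rarefaction wave that converges uniformly to the centered fan. These waves are recalled in Section \ref{sec2}. Terms that refer to an absent wave are omitted, and $X_i=0$ for a rarefaction.

\begin{definition}\label{def}
Fix a smooth profile $U^\sharp(x)$, with positive density and temperature, equal to $U_\pm$ for $\pm x\ge1$. A \emph{weak solution} on $[0,T)$ with data $U^{\rm in}$ is a triple $(\rho,\bu,\theta)$ with $\rho\ge0$, $\theta>0$ and the following properties.
\begin{enumerate}
\item Locally in time, $\fe(U|U^\sharp)\in L^\infty_tL^1$, and $\log(\theta/\theta^\sharp)$ and $\theta^{3/2}-(\theta^\sharp)^{3/2}$ belong to $L^2_tH^1$. In case (V), also $\bu-u^\sharp e_1\in L^2_tH^1$.
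\item The equations \eqref{NSF} and the initial conditions hold in distributions, where $\sigma$ is a measure bounded below by the right side of \eqref{prod}. In case (V) the continuity equation also holds in the renormalized sense.
\item For almost every $t$,
\begin{multline}\label{energy}
\int_\Omega\fe(U|U^\sharp)(t)+\int_{[0,t]\times\Omega}\theta^\sharp\,d\sigma\\
\le\int_\Omega\fe(U^{\rm in}|U^\sharp)-\int_0^t\!\!\int_\Omega W(U^\sharp)_x\cdot\big(f(U)-f(U^\sharp)-G\big).
\end{multline}
\end{enumerate}
\end{definition}

Inequality \eqref{energy} is the total energy inequality, normalized at infinity; compare \cite{FN12,JJN}. No local energy balance is required.

\subsection{The main results}

We assume that near $(\rho_-,\theta_-)$ the gas obeys the polytropic relation
\begin{equation}\label{poly}
p=(\gamma-1)\rho e\qquad\text{for some }\gamma>1 .
\end{equation}
It implies genuine nonlinearity and $p_\theta>0$. Let $U^R(x)=U_\pm$ for $\pm x>0$.

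\begin{theorem}[Three-dimensional viscous gas]\label{thmV}
Consider case {\rm(V)}, and let $U_-$ be a state near which \eqref{poly} holds. For every $E_0>0$ there are positive constants $\delta,\ell,C$ with the following property. Suppose that $\delta_1+\delta_2+\delta_3\le\delta$ and
\begin{equation}\label{data}
\int_\Omega\fe(U^{\rm in}|U^R)\le E_0 .
\end{equation}
Then for every weak solution on $[0,T)$, $T\le\infty$, there are Lipschitz shifts $X_1,X_3,Z$ such that
\begin{gather}
\esssup_{t<T}\int_\Omega\fe(U|\bar U)+\int_0^T\Big(\|\nabla(\bu-\bar ue_1)\|_{L^2}^2+\|\nabla(\theta-\bar\theta)\|_{L^2}^2\Big)dt\le C,\label{main1}\\
\int_0^T\Big(\sup_{x_0\in\R}\int_{\{|x-x_0|<1\}}\fe(U|\bar U)\Big)^2dt\le C .\label{main2}
\end{gather}
If $T=\infty$, then in addition
\begin{equation}\label{main3}
\sup_{x\in\R}\big|\widetilde{U-\bar U}\big|(t,x)+|\dot X_1(t)|+|\dot X_3(t)|+|\dot Z(t)|\longrightarrow0\qquad\text{as }t\to\infty .
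\end{equation}
If $\delta_2=0$, then \eqref{poly} can be replaced by genuine nonlinearity at $U_-$.
\end{theorem}

\begin{theorem}[Ideal gas without viscosity]\label{thmI}
Consider case {\rm(I)}, and let $U_-$, $E_0>0$ and $N>1$ be given. There are positive constants $\delta,\ell,C$ such that the conclusions of Theorem \ref{thmV}, without the velocity gradient in \eqref{main1}, hold for every weak solution satisfying $\delta_1+\delta_2+\delta_3\le\delta$, \eqref{data} and
\[
N^{-1}\le\rho,\theta\le N,\qquad|u|\le N .
\]
\end{theorem}

\begin{remark}
Both theorems cover all four combinations of shocks and rarefactions. By \eqref{main2}, the solution converges to the composite wave in the energy norm on space-time boxes of unit size, uniformly in the position of the box. In Theorem \ref{thmV} the data may be far from planar, may contain vacuum, and need not be bounded.
\end{remark}

\begin{remark}\label{laws}
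The laws $p=\theta^{5/2}P(\rho\theta^{-3/2})+p_R(\theta)$ of \cite{FN}, with the third law, satisfy \eqref{growth} whenever $p_R$ is smooth, convex and increasing, and equals $a\theta^4$, $a>0$, for large $\theta$. Condition \eqref{poly} holds with $\gamma=5/3$ if $p_R$ is a multiple of $\theta^{5/2}$, possibly zero, near $\theta_-$. In particular the gas may be the monatomic ideal gas on any prescribed compact range of $(\rho,\theta)$. For the pure radiation law $p_R=a\theta^4$, the theorem covers only patterns without a contact wave.
\end{remark}

\begin{remark}
The admissible wave strength depends on $E_0$, as in \cite{ZZ}. We do not treat strong waves. The theorems concern all weak solutions and do not depend on how they are constructed. Existence in case (V) is discussed in Section \ref{secex}. In case (I) the existence of bounded solutions for large data is open, so the bound $N$ is a hypothesis.
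\end{remark}

\subsection{Main difficulties and key ideas of the proof}

The $a$-contraction method multiplies the relative energy by a weight that varies across the shock. For our solutions this is impossible: there is no local energy balance, and in case (V) the energy flux is not known to be integrable.

We therefore leave the energy unweighted and put the weight on the coarse-grained perturbation $V=\widetilde{U-\bar U}$. If $\ell$ is large compared with the energy, then $V$ is uniformly small. Its equation follows from \eqref{avg} alone. The weighted estimate for $V$ is used only for the modes that cross a wave transversally, as in Goodman's method \cite{Go}. The weight has size $\delta$, so the errors caused by the large fluctuation $U-\bar U-V$ carry a small factor. The remaining mode is handled by a shift and the Poincar\'e-type inequality of Kang and Vasseur \cite{KV1}.

The second difficulty is to bound the fluctuation by the dissipation at all amplitudes. In case (V) we adapt the pressure estimate of \cite{Li,FN} and use it as a compensating functional, in the spirit of \cite{Va,SK}. In case (I) neither the density nor the velocity is dissipated, and the linear Kawashima--Shizuta argument used in \cite{GLWX} does not apply to large jumps. We pair the momentum equation with the entropy balance, in the manner of the div-curl lemma \cite{Ta}. The kinetic terms cancel exactly, and the remaining term $\rho(p-p_-)(s_--s)$ is coercive on the whole isotherm $\theta=\theta_-$. Thus heat conduction damps acoustic fluctuations of any size.

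The third difficulty is the contact wave. In Eulerian coordinates it produces a quadratic term with coefficient $t^{-1/2}$, which is too large. This term cancels when the wave is transported by the smoothed mass coordinate. The remaining terms are controlled by the shift $Z$ and by a weighted estimate for the acoustic modes related to that of \cite{HLM}.

Section \ref{sec2} collects the properties of the waves. Section \ref{sec3} defines the shifts and deduces the theorems from an a priori estimate. Section \ref{sec4} estimates the fluctuation, and Section \ref{sec5} the relative energy. Section \ref{sec6} closes the argument.

\smallskip
\noindent$\bullet$ \textbf{Notations.} Let $U_\circ=(\rho_-,0,S_-)$. A subscript $\circ$ means evaluation at $U_\circ$, and a bar means evaluation at $\bar U$. The constants $c_0,C_0$, and those in $O(\cdot)$, depend only on the gas, the torus, $U_-$ and $N$. We shall fix, in this order, a large number $K$, a small number $\eps$, an energy level $M\ge1$, the length $\ell=M/\eps^2$, and finally $\delta\le\eps$. The constants $c,C$ may depend on $K,\eps,M$, but not on $\delta$ or $T$. We write $\|\cdot\|_q$ for the $L^q$ norm and set $\tau=t+\delta^{-2}$.

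\section{Preliminaries}\label{sec2}

Let $r_1,r_2,r_3$ be eigenvectors of $f'(U_\circ)$ that are orthonormal for $H_\circ$, oriented so that $\Gamma_i=\nabla\lambda_i\cdot r_i>0$ for $i=1,3$. For $V\in\R^3$ we put
\[
\omega_j=r_j\cdot H_\circ V,\qquad|V|^2=\omega_1^2+\omega_2^2+\omega_3^2 .
\]
Then $H_\circ r_i\cdot f''(U_\circ)(r_i,r_i)=\Gamma_i$. We measure the strength $\delta_j$ by the jump of $\omega_j$ across the $j$-th wave.

\subsection{Relative energy}

Let $\bar U$ and $\bar U'$ be near $U_\circ$, and write $\eta=\eta(U|\bar U)$. Convexity and \eqref{growth} give, as in \cite{FN,FN12},
\begin{equation}\label{eta}
\eta\simeq\rho|u-\bar u|^2+\min\big(|\rho-\bar\rho|^2,|\rho-\bar\rho|^{5/3}\big)+|\theta-\bar\theta|^2+|\theta-\bar\theta|^4 .
\end{equation}
In case (I) we simply have $\eta\simeq|U-\bar U|^2$. Consequently
\begin{equation}\label{eta2}
|U-\bar U|\le C_0(\eta^{1/2}+\eta),\qquad\eta\le C_0\big(\eta(U|\bar U')+|\bar U-\bar U'|^2\big).
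\end{equation}
Define $f(U|\bar U)=f(U)-f(\bar U)-f'(\bar U)(U-\bar U)$, and define $p(U|\bar U)$ in the same way. Then
\begin{equation}\label{relf}
\begin{gathered}
f(U|\bar U)=\big(0,\ \rho(u-\bar u)^2+p(U|\bar U),\ (S-\rho\bar s)(u-\bar u)\big),\\
|f(U|\bar U)|\le C_0\big(\eta+(\eta^{1/2}+\eta^{3/4})|u-\bar u|\big).
\end{gathered}
\end{equation}
For a vector $\mathbf d$, let $dp,du,d\theta$ denote the derivatives of $p,u,\theta$ at $\bar U$ in the direction $\mathbf d$. Gibbs' relation gives
\begin{equation}\label{Hd}
\bar H\mathbf d\cdot(U-\bar U)=dp\,\frac{\rho-\bar\rho}{\bar\rho}+du\,\rho(u-\bar u)+d\theta\,(S-\rho\bar s).
\end{equation}

\subsection{Approximate rarefaction wave}

Suppose the $i$-wave is a rarefaction, and let $w_l<w_r$ be the values of $\lambda_i$ at its end states. As in \cite{MN86}, let $w$ solve
\[
w_t+ww_x=0,\qquad w(0,x)=\frac{w_r+w_l}2+\frac{w_r-w_l}2\tanh(\delta_ix).
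\]
Let $U^i(t,x)$ be the point of the rarefaction curve at which $\lambda_i=w$. Then $U^i_t+f(U^i)_x=0$. Put $h_i=w_x/\Gamma_i$. The method of characteristics gives the following lemma.

\begin{lemma}\label{lemR}
We have $U^i_x=h_i(r_i+O(\delta))$, $|\partial_xh_i|\le2\delta_ih_i$, $|U^i_{xx}|\le C_0\delta h_i$, and
\[
\|h_i\|_\infty+\|U^i_{xx}\|_1\le C_0\min(\delta_i^2,1/t),\qquad0<h_i\le C_0\delta_i^2e^{-2\delta_i\operatorname{dist}(x,[w_lt,w_rt])}.
\]
\end{lemma}

\subsection{Viscous shock wave}

Put $\nu=(2+b_0)\mu_\circ$ in case (V) and $\nu=0$ in case (I). With $du,d\theta$ evaluated at $U_\circ$ in the direction $r_i$, let
\[
\mathbf b_i=\big(\sqrt\nu\,du,\ \sqrt{\kappa_\circ/\theta_\circ}\,d\theta\big),\qquad\beta_i=|\mathbf b_i|^2>0 .
\]

\begin{lemma}\label{lemS}
Suppose the $i$-wave is a shock with speed $\Lambda_i$. It has a planar viscous profile $U^i$, and there is an increasing function $\alpha:\R\to(0,1)$ with $\alpha(0)=\frac12$ such that, with $h_i=\delta_i\alpha'$,
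\begin{equation}\label{alpha}
U^i_x=-h_i(r_i+O(\delta)),\qquad\alpha'=\frac{\Gamma_i\delta_i}{2\beta_i}(1+O(\delta))\,\alpha(1-\alpha).
\end{equation}
Moreover $|h_i'|\le C_0\delta_ih_i$, $|U^i_{xx}|\le C_0\delta h_i$ and $h_i\le C_0\delta_i^2e^{-c_0\delta_i|x|}$.
\end{lemma}

\begin{proof}
This is the standard center manifold reduction \cite{MP,Pe}; see also \cite{KVW25,GLWX}. Integrate the traveling wave equations for mass, momentum and total energy once. This gives a planar ODE in case (V) and a scalar ODE in case (I). At zero strength its linearization has a simple zero eigenvalue, in the direction $r_i$, and no other eigenvalue on the imaginary axis. Parametrize the center manifold by $\omega=r_i\cdot H_\circ(U-U_\circ)$. Then $\omega'$ is a smooth function of $\omega$ that vanishes at the end values $\omega_l>\omega_r$. Projecting the equation on the left eigenvector gives
\[
\omega'=\Big(\frac{\Gamma_i}{2\beta_i}+O(\delta)\Big)(\omega-\omega_l)(\omega-\omega_r).
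\]
Take $\alpha=(\omega_l-\omega)/\delta_i$.
\end{proof}

From now on $U^i$, $\alpha$ and $h_i$ are evaluated at $x-\Lambda_it-X_i(t)$. We shall use the inequality \cite[Lemma 2.9]{KV1}
\begin{equation}\label{poincare}
\Var(k):=\int_0^1\Big|k-\int_0^1k\Big|^2d\alpha\le\frac12\int_0^1\alpha(1-\alpha)|k'(\alpha)|^2d\alpha .
\end{equation}

\subsection{Viscous contact wave}

On the isobar $p=p_*$, the temperature is an increasing function of $v=1/\rho$. By \eqref{poly}, $\theta\,ds=\frac\gamma{\gamma-1}p_*\,dv$ there. The contact wave $\cC=(\rho^c,m^c,S^c)$ takes its values on this isobar and is defined by
\[
v_t=u_z,\qquad u=\frac{\gamma-1}{\gamma p_*}\kappa\rho\,\theta_z,\qquad v=v(z/\sqrt\tau),\quad v(-\infty)=v_*,\quad v(+\infty)=v^* .
\]
This is the self-similar solution of a uniformly parabolic scalar equation. Its derivatives satisfy Gaussian bounds; see \cite{HXY}.

\begin{lemma}\label{lemC}
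Let $\mathsf g=\delta_2e^{-c_0z^2/\tau}$. Then
\[
|\cC_z|+|u^c|\le C_0\tau^{-1/2}\mathsf g,\qquad|\cC_t|+|\cC_{zz}|+|u^c_z|+|f(\cC)_z|\le C_0\tau^{-1}\mathsf g .
\]
If $G^c$ and $\sigma^c$ are computed from $\cC$ with $\partial_x$ replaced by $\rho^c\partial_z$, then
\begin{equation}\label{Ceq}
\cC_t-m^c\cC_z+\rho^cf(\cC)_z=\rho^cG^c_z+\sigma^ce_S+O(\tau^{-3/2}\mathsf g).
\end{equation}
\end{lemma}

The error in \eqref{Ceq} consists of $u^c_t$ and the viscous terms. Define the position $x_2(t)$ of the contact by $y(t,x_2)=Z$, and put
\[
h_2=\delta_2\tau^{-1/2}e^{-|x-x_2|/\sqrt\tau}.
\]

\section{Proof of main results}\label{sec3}

\subsection{Reformulation and construction of shifts}

We put
\[
V=\widetilde{U-\bar U}=(V_\rho,V_m,V_S),\qquad\hat U=\bar U+V,
\]
and define the shifts by $X_i(0)=Z(0)=0$ and
\begin{equation}\label{shifts}
\dot X_i=-\frac K{\delta_i}\int_\R\bar HV\cdot U^i_x\,dx\quad\text{(for a shock)},\qquad\dot Z=-\frac K{\delta_2\sqrt\tau}\int_\R\bar HV\cdot\cC_z\,dx .
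\end{equation}
On bounded time intervals $\tilde U$ is bounded and $\tilde\rho$ is bounded below, because the relative energy is finite. Hence the right sides of \eqref{shifts} are bounded, measurable in $t$, and Lipschitz in $(X_1,X_3,Z)$. So \eqref{shifts} has a unique solution.

Let $\bar G$ and $\bar\sigma$ be computed from $\bar U$, and define the residual $\br$ by
\begin{equation}\label{res}
\bar U_t+f(\bar U)_x=\bar G_x+\bar\sigma e_S+\br .
\end{equation}
The function $\bar W-W(U^\sharp)$ is Lipschitz and decays exponentially in $x$, so it is an admissible test function in \eqref{avg}. Combining the result with \eqref{energy}, we get $\cE(t):=\int_\Omega\fe(U|\bar U)\le\cE^*(t)$ for almost every $t$, where
\begin{multline}\label{Estar}
\cE^*(t)=\cE(0)-\int_{[0,t]\times\Omega}\bar\theta\,d\sigma\\
-\int_0^t\!\!\int_\Omega\Big[\bar W_t\cdot(U-\bar U)+\bar W_x\cdot\big(f(U)-f(\bar U)-G\big)\Big].
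\end{multline}
Here $\cE(0)$ is computed from $U^{\rm in}$. Note that $\cE^*$ is a continuous function minus a nondecreasing one.

\subsection{A priori estimates}

Write
\[
\psi=\bu-\bar ue_1,\quad\vartheta=\theta-\bar\theta,\quad\xi=\log(\theta/\bar\theta),\quad\bB=\nabla\bu-\frac\theta{\bar\theta}\nabla(\bar ue_1),
\]
and $|A|_0^2=\bS_0(A):A\ge0$. Let $\sigma_d\ge0$ be the difference between $\sigma$ and the right side of \eqref{prod}. The relative dissipation is
\[
\cD=\int_\Omega\bar\theta\Big(\frac\mu\theta|\bB|_0^2+\kappa|\nabla\xi|^2+\sigma_d\Big),
\]
with $\mu=0$ in case (I). We write $\sigma_d$ as if it were a function, and every differential inequality is meant after integration in time. The part of $\sigma_d$ that is singular in time enters only linearly, through \eqref{avg} and \eqref{Estar}, and obeys the same bounds.

The weights attached to the waves are
\[
h=h_1+h_2+h_3,\qquad g_1=h_1,\quad g_2=\tau^{-1/2}h_2,\quad g_3=h_3,\qquad g=g_1+g_2+g_3 .
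\]
We put
\begin{gather*}
\cG_j=\int_\R g_j|V|^2,\qquad\cG_j^\perp=\int_\R g_j\sum_{k\ne j}\omega_k^2,\qquad\cG=\sum_j\cG_j,\qquad\cG^\perp=\sum_j\cG_j^\perp,\\
\cX=\delta_1\dot X_1^2+\delta_3\dot X_3^2+\delta_2\sqrt\tau\,\dot Z^2,\qquad\cA=\cD+\int_\Omega h^2\eta(U|\bar U)+\|\br\|_2^2 .
\end{gather*}
To measure the fluctuation, let $\cQ(k)=\|k-\tilde k\|_2^2+\ell^2\|\tilde k_x\|_2^2$. Fix a smooth nondecreasing function $b(\rho)\le\rho$ that equals $\rho$ for $\rho\le2\rho_\circ$ and is constant for $\rho\ge3\rho_\circ$. Put $B=b(\rho)-\bar\rho$, and
\[
\cN=\begin{cases}\displaystyle\cQ(B)+\int_{\{\rho>2\rho_\circ\}}\rho^{5/3}&\text{in case (V)},\\[3mm]
\cQ(\rho-\bar\rho)+\cQ(\psi)&\text{in case (I)},\end{cases}\qquad\qquad\cF=\cA+\cN .
\]

\begin{proposition}[a priori estimates]\label{prop}
There are $K$ and $\eps$, depending only on the same data as $C_0$, such that the following holds for every $M\ge1$ and all sufficiently small $\delta$. If the solution exists beyond time $T$ and
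\begin{equation}\label{apriori}
\cE(0)\le M,\qquad\cE(t)\le M\quad\text{for almost every }t\in[0,T],
\end{equation}
then
\[
\cE^*(T)\le\cE(0)+1,\qquad\int_0^T(\cF+\cG+\cX)\,dt\le C .
\]
\end{proposition}

The proof occupies Sections \ref{sec4}--\ref{sec6}.

\subsection{Asymptotic stability}

We deduce Theorems \ref{thmV} and \ref{thmI}. The bootstrap argument of Section \ref{secboot} shows that \eqref{apriori} holds on the whole interval of existence, with $M$ determined by $E_0$. Hence $\int\cF\,dt\le C$. Estimate \eqref{main1} then follows from \eqref{grad} below, and \eqref{main2} from Lemma \ref{static}(iii).

By \eqref{avg}, \eqref{res} and Lemma \ref{static},
\[
\|V\|_\infty\le C\cF^{1/4},\qquad\|V_t\|_\infty\le C(\cF^{1/4}+\cF).
\]
If $T=\infty$, the integrals of both right sides over $[t,t+1]$ tend to zero. Therefore $\|V(t)\|_\infty\to0$, and \eqref{shifts} gives \eqref{main3}. \qed

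\section{Estimates of the fluctuation}\label{sec4}

In Sections \ref{sec4} and \ref{sec5} we assume \eqref{apriori}. We also assume that $K\eps$ is small, and that $\delta$ is small in terms of $\ell$. By \eqref{eta2} and $\ell=M/\eps^2$,
\begin{equation}\label{Vsmall}
\|V\|_\infty+\|\tilde\rho-\rho_\circ\|_\infty+\|\tilde m\|_\infty\le C_0\eps,\qquad\|V\|_{H^1}+\|V_x\|_\infty+\cN\le C .
\end{equation}
Since $\dot x_2=(\tilde m+\dot Z)/\tilde\rho$, it follows that
\begin{equation}\label{speeds}
|\dot X_1|+|\dot X_3|+|\dot Z|+|\dot x_2|\le C_0K\eps .
\end{equation}
Thus the three waves separate at a fixed rate, and $|y-Z|\simeq|x-x_2|$. Section \ref{sec2} gives
\begin{equation}\label{weights}
|\bar U_x|+|\bar U_t|\le C_0h,\qquad h\le C_0\delta^2,\qquad h^2\le C_0\delta g,\qquad|\partial_xh_j|\le C_0\delta h_j .
\end{equation}
The last bound says that the weights vary slowly on the scale $\ell$. In particular $\varrho*h_j^n\le C_0h_j^n$ for $n=1,2$. We use this without further mention when a weight is moved through a convolution.

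\subsection{Wave interaction estimates}

Let $a_1=\int_x^\infty h_1$ and $a_3=\int_{-\infty}^xh_3$.

\begin{lemma}\label{inter}
For $j\ne k$ and $i=1,3$,
\begin{gather}
\big\|h_j|\bar U-U^j|\big\|_{L^1\cap L^\infty}+\|h_jh_k\|_{L^1\cap L^\infty}+\|a_ih_2\|_1\le C/\tau,\label{int1}\\
|\bar U_{xx}|+|\bar G_x|+\bar\sigma\le C_0g_2+C(\delta g+h_2|V_x|).\label{int2}
\end{gather}
The residual has the form
\begin{equation}\label{rform}
\br=-\dot X_1U^1_x-\dot X_3U^3_x-(\dot Z+V_m)\cC_z+\br_1+h_2\br_2+\br_3,
\end{equation}
where $|\br_1|\le C_0g_2|V|$, $\|\br_2\|_2\le C\|V_x\|_2$, $\|\br_2\|_\infty\le C$, and $\|\br_3\|_{L^1\cap L^\infty}\le C/\tau$.
\end{lemma}

\begin{proof}
Cut the line halfway between the waves $j$ and $k$. On each side one of the two factors is exponentially small. So each contribution to \eqref{int1} is at most $C\delta_j\delta_k(\mathsf e_j+\mathsf e_k)$, where $\mathsf e_i=e^{-c\delta_it}$ for $i=1,3$ and $\mathsf e_2=e^{-ct/\sqrt\tau}$. This is at most $C/\tau$. Estimate \eqref{int2} follows from $U^2_{xx}=\tilde\rho^2\cC_{zz}+\tilde\rho_x\cC_z$ and $|\tilde\rho_x|\le C_0|V_x|+Ch$.

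A shock leaves only the residual $-\dot X_iU^i_x$. The dissipative terms of a rarefaction belong to $\br_3$ by Lemma \ref{lemR}. The cross terms between different waves belong to $\br_3$ by \eqref{int1}, except those containing $h_2V_x$, which belong to $h_2\br_2$.

For the contact, $U^2_t=\cC_t-(\tilde m+\dot Z)\cC_z$ and $U^2_x=\tilde\rho\,\cC_z$. By \eqref{Ceq} its residual is
\[
-(\dot Z+\tilde m-m^c)\cC_z+O\big(g_2|\tilde\rho-\rho^c|+h_2|\partial_x(\tilde\rho-\rho^c)|+\tau^{-1}h_2\big).
\]
Now write $\tilde U-U^2=V+(\varrho*\bar U-\bar U)+(\bar U-U^2)$. The term $V$ produces $-V_m\cC_z$, $\br_1$ and a part of $h_2\br_2$. The last term contributes to $\br_3$ by \eqref{int1}. For the middle term use $|\varrho*k-k|\le\ell\,\varrho*|k_x|$, together with $|\bar\rho_x|\le C_0h$, $|\bar m_x|\le C_0g$ and \eqref{int2}. It contributes to $\br_3$ and $h_2\br_2$, because $\|h_2g+g_2h\|_{L^1\cap L^\infty}\le C/\tau$.
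\end{proof}

\subsection{Comparison with the coarse-grained state}

We call a function $k$ \emph{negligible} if $k=k_1+k_2$ with $\|k_1\|_1+\|k_2\|_2^2\le C\cF$. This class is stable under coarse-graining, and for negligible $k$,
\begin{equation}\label{pair}
\Big|\int k\,\zeta\Big|\le C\big(\cF\|\zeta\|_\infty+\sqrt\cF\,\|\zeta\|_2\big).
\end{equation}

\begin{lemma}\label{static}
For almost every $t\in[0,T]$ the following hold.
\begin{enumerate}
\item[(i)] The quantities $\|V_x\|_2^2$, $\|hV\|_2^2$, $\|\eta(U|\hat U)\|_1$, $\|f(U|\hat U)\|_1$, $\|u-\hat u\|_2^2$ and $\|\log(\theta/\hat\theta)\|_2^2$ are at most $C\cF$.
\item[(ii)] The functions $U-\hat U$, $f(U)-f(\hat U)$ and $G-\bar G$ are negligible. Moreover $\sigma-\bar\sigma=k_1+hk_2$, where $\|k_1\|_1\le C\cD$ and $k_2$ is negligible.
\item[(iii)] $\|V\|_\infty^2+\sup_{x_0}\int_{\{|x-x_0|<1\}}\fe(U|\bar U)\le C\sqrt\cF$.
\end{enumerate}
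\end{lemma}

\begin{proof}
We first treat case (V).

\noindent$\bullet$ \textbf{Velocity and temperature.} We have $\mu/\theta\ge c_0$, $\bB=\nabla\psi+O(h|\vartheta|)$, and $\int|\nabla\psi|_0^2\ge\|\nabla\psi\|_2^2$. With the growth of $\kappa$ this gives
\begin{equation}\label{grad}
\|\nabla\psi\|_2^2+\|\nabla\vartheta\|_2^2+\|\nabla\xi\|_2^2+\|\nabla(\theta/\bar\theta)^{3/2}\|_2^2\le C\cA .
\end{equation}
By \eqref{eta}, the set where $|\psi|>1$ or $|\xi|>\frac12$ has measure at most $C_0M\le\ell/2$. If $k$ vanishes outside this set, Poincar\'e's inequality on cells of length $\ell$ gives $\|k\|_{H^1}\le C\|\nabla k\|_2$. We apply this to $\psi-\mathsf T\psi$, where $\mathsf T$ truncates each component at $\pm1$, to $(|\xi|-\frac12)_+$, and to $((\theta/\bar\theta)^{3/2}-3)_+$. On the hot set $\mathcal H=\{\theta>4\bar\theta\}$, Sobolev's inequality and the energy bound then give
\begin{equation}\label{hot}
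\int_{\mathcal H}\theta^4\le C\min(\cA^{4/3},1)\le C\cA .
\end{equation}

Define a planar state by
\[
\rho^\flat=\bar\rho+\tilde B,\qquad\bu^\flat=\bar ue_1+\widetilde{\mathsf T\psi},\qquad\theta^\flat=\bar\theta+\tilde\vartheta,
\]
and let $V^\flat=U^\flat-\bar U$ and $\chi=\bu-\bu^\flat$. Since $B^2+|\mathsf T\psi_1|^2+\vartheta^2\le C_0\eta(U|\bar U)$, we have $\|V^\flat\|_\infty\le C_0\eps$ and $\|V^\flat\|_2\le C$. The same bound and \eqref{grad} give
\begin{equation}\label{flat}
\begin{gathered}
\|\chi\|_{H^1}^2+\|\theta-\theta^\flat\|_{H^1}^2+\|hV^\flat\|_2^2\le C\cA,\qquad\|V^\flat_x\|_2^2\le C\cF,\\
\|\widetilde{\mathsf T\psi}\|_\infty^2\le C\min(1,\sqrt\cA).
\end{gathered}
\end{equation}
The last estimate uses the one-dimensional inequality $\|k\|_\infty^2\le\|k\|_2\|k_x\|_2$.

\noindent$\bullet$ \textbf{Proof of (i) and (iii).} We have $\rho-\rho^\flat=(B-\tilde B)+(\rho-b(\rho))$, and $\rho$ is bounded in $L^\infty+L^{5/3}$, so that $\int\rho|\chi|^2\le C\|\chi\|_{H^1}^2$. Hence \eqref{eta}, \eqref{hot} and \eqref{flat} give
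\[
\int\eta(U|U^\flat)\le C\min(1,\cF).
\]
Since $V-V^\flat=\widetilde{U-U^\flat}+(\varrho*V^\flat-V^\flat)$, it follows from \eqref{eta2} that $\|V-V^\flat\|_{H^1}^2\le C\cF$. This proves the bounds for $V_x$ and $hV$. It also gives
\[
\int\eta(U|\hat U)\le C\min(1,\cF),\qquad\|u-\hat u\|_{L^2\cap L^4}^2\le C\cF .
\]
The bound for $f(U|\hat U)$ now follows from \eqref{relf} and H\"older's inequality. For the logarithm use
\[
|\log(\theta/\hat\theta)|\le C_0\big(|\theta-\hat\theta|+(|\xi|-\tfrac12)_+\big).
\]
Next, $\|V\|_\infty^2\le C\|V\|_2\|V_x\|_2\le C\sqrt\cF$. The local energy in (iii) is at most $M$. By \eqref{eta2} and \eqref{flat} it is also at most $C(\cF+\sqrt\cF)$. This proves (iii).

\noindent$\bullet$ \textbf{Proof of (ii).} The first two claims follow from (i) and \eqref{eta2}. Next,
\begin{equation}\label{stress}
\bS-\bar\bS=\mu\,\bS_0(\bB)+O\big(h(|\vartheta|+\vartheta^2)\big),\qquad|\mu\,\bS_0(\bB)|\le C_0(1+\theta1_{\mathcal H})\sqrt{\mu/\theta}\,|\bB|_0 .
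\end{equation}
The heat fluxes differ by $\kappa\xi_x+O(h|\kappa-\bar\kappa|)$. Outside $\mathcal H$ these terms have $L^2$ norm at most $C\sqrt\cA$. On $\mathcal H$ they have $L^1$ norm at most $C\cA$, by \eqref{hot}. Finally,
\[
\sigma-\bar\sigma=\sigma_d+\frac\mu\theta|\bB|_0^2+\kappa|\nabla\xi|^2+h\,O\big(\mu|\bB|_0+\kappa|\nabla\xi|+h|\vartheta|+h\theta^31_{\mathcal H}\big),
\]
and the last bracket is negligible for the same reasons.

In case (I), take $(\rho^\flat,u^\flat,\theta^\flat)=(\bar\rho,\bar u,\bar\theta)+\tilde\Phi$, where $\Phi=(\rho-\bar\rho,\psi,\vartheta)$. Estimate \eqref{grad} holds without the velocity, so $\cQ(\Phi)\le C\cF$. This gives $\int\eta(U|U^\flat)+\|V^\flat_x\|_2^2+\|hV^\flat\|_2^2\le C\cF$ directly. The rest of the proof is the same, and all relative quantities are now bounded by $C_0\eta$.
\end{proof}

We write $\Err$ for any function of time that satisfies
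\begin{equation}\label{Err}
\int_0^T|\Err|\,dt\le C\delta^{1/2}\Big(1+\int_0^T(\cF+\cG+\cX)\,dt\Big).
\end{equation}
By \eqref{eta2}, we have pointwise
\begin{equation}\label{split}
\eta(U|\bar U)+\psi_1^2\le C_0\big(|V|^2+\eta(U|\hat U)+|u-\hat u|^2\big).
\end{equation}
By \eqref{weights} and \eqref{rform}, $\|\br\|_\infty\le C\delta$ and
\[
\|hV\|_2^2+\int h^2\eta(U|\bar U)+\|\br\|_2^2\le C\delta(\cF+\cG+\cX)+C\tau^{-2}.
\]
Also $\|V\|_\infty\le C\cF^{1/4}$ and $\|\tau^{-1}\|_{L^{4/3}(0,\infty)}\le C\delta^{1/2}$. Therefore
\begin{equation}\label{errs}
\cA-\cD,\quad\big(\|hV\|_2+\|\br\|_2\big)\sqrt\cF,\quad\tau^{-1}\|V\|_\infty,\quad\delta\tau^{-3/2}\qquad\text{are all }\Err .
\end{equation}

\subsection{Space-time estimates for density and velocity}

The next lemma transfers the dissipation to the variables that are not dissipated.

\begin{lemma}\label{KS}
$\displaystyle\int_0^T\cN\,dt\le C+C\int_0^T\cA\,dt$.
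\end{lemma}

We use the operator
\[
\cB k=-\ell^2\tilde k_x\,e_1+\nabla\Delta^{-1}(k-\langle k\rangle),\qquad\dv\cB k=k-\tilde k .
\]
In case (I) the second term is absent. For $1<q<\infty$, Calder\'on--Zygmund theory gives $\|\nabla\cB k\|_q\le C\|k-\tilde k\|_q$ and $\|\cB k\|_q\le C\|k\|_q$. The operator $\cT=\cB\dv$ is symmetric and bounded on $L^q$. Also $\|\cB k\|_2^2\le C\cQ(k)$.

\begin{proof}[Proof in case {\rm(V)}]
Let $\varphi=\cB B$ and $\cK=\int(\rho\bu-\bar me_1)\cdot\varphi$. Since $B$ is bounded,
\[
|\cK|\le C,\qquad\|\varphi\|_2\le C\sqrt\cN,\qquad\|B-\tilde B\|_q+\|\nabla\varphi\|_q\le C\cN^{1/q}\quad(2\le q<\infty).
\]
The renormalized continuity equation gives
\[
\varphi_t=-\cT(b(\rho)\bu-\bar me_1)+\cB k,\qquad k=(b-\rho b')\dv\bu-\br_\rho .
\]
The function $b-\rho b'$ is bounded and vanishes for $\rho\le2\rho_\circ$, so $\|k\|_2^2\le C\cA$. After the usual regularization \cite{Li,FN}, we may test the momentum equation with $\varphi$:
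\begin{align*}
\dot\cK={}&\int(p-\bar p)(B-\tilde B)+\int(\rho\bu\otimes\bu-\bar\rho\bar u^2e_1\otimes e_1):\nabla\varphi\\
&-\int\big[(\bS-\bar\bS):\nabla\varphi+\br_m\varphi_1\big]+\int(\rho\bu-\bar me_1)\cdot\varphi_t=:I_1+I_2+I_3+I_4 .
\end{align*}
Let $\mathsf v=\|\bu^\flat\|_\infty$. By \eqref{flat} and $\cN\le C$,
\[
\mathsf v^2\cN\le C\Xi,\qquad\text{where}\quad\Xi=\delta\cN+\sqrt{\cA\cN}+\cA .
\]
Write $\rho=\rho^\flat+\rho_1+\rho_2$ with $\rho_1=B-\tilde B$ and $\rho_2=\rho-b(\rho)$, so that $\|\rho_2\|_{5/3}\le\cN^{3/5}$. If $F$ is a smooth function of $(\rho,u,\theta)$, then \eqref{grad} and \eqref{flat} give
\begin{equation}\label{planar}
\big\|\partial_x\big(F(U^\flat)-F(\bar U)\big)-F_\rho(U^\flat)\tilde B_x\big\|_2\le C\sqrt\cA .
\end{equation}
Also $\int\zeta\,(B-\tilde B)=\ell^2\int\zeta_x\tilde B_x$ for a planar function $\zeta$.

\noindent$\bullet$ \textbf{Estimates on $I_1$.} Split
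\[
p-\bar p=\big[p(\rho,\theta^\flat)-p(\rho^\flat,\theta^\flat)\big]+\big[p(\rho^\flat,\theta^\flat)-\bar p\big]+\big[p(\rho,\theta)-p(\rho,\theta^\flat)\big].
\]
Since $B-\tilde B=b(\rho)-\rho^\flat$, the monotonicity and growth of $p$ show that the first bracket contributes at least $c\|B-\tilde B\|_2^2+c\int_{\{\rho>2\rho_\circ\}}\rho^{5/3}$. By \eqref{planar}, the second contributes at least $c\ell^2\|\tilde B_x\|_2^2-C\sqrt{\cA\cN}$. The third is bounded by $C_0(1+\rho_2)|\theta-\theta^\flat|+C_0\theta^41_{\mathcal H}$. By \eqref{hot} and \eqref{flat}, it contributes at most $C\Xi$ in absolute value. Thus $I_1\ge c\cN-C\Xi$.

\noindent$\bullet$ \textbf{Estimates on $I_2$.} Write
\[
\rho\bu\otimes\bu=\rho^\flat\bu^\flat\otimes\bu^\flat+(\rho_1+\rho_2)\bu^\flat\otimes\bu^\flat+(b+\rho_2)(\bu^\flat\otimes\chi+\chi\otimes\bu^\flat+\chi\otimes\chi).
\]
A planar tensor pairs with $\nabla\varphi$ only through its $11$-component. So the first term, with the reference subtracted, contributes at most $C(\mathsf v^2\cN+\sqrt{\cA\cN})$ by \eqref{planar}. The second contributes at most $C\mathsf v^2(\cN+\cN^{3/5}\cN^{2/5})$. The third contributes at most
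\[
C\big(\|\chi\|_2+\|\chi\|_4^2\big)\|\nabla\varphi\|_2+C\|\rho_2\|_{5/3}\big(\|\chi\|_6\|\nabla\varphi\|_{30/7}+\|\chi\|_6^2\|\nabla\varphi\|_{15}\big).
\]
Thus $|I_2|\le C\Xi$.

\noindent$\bullet$ \textbf{Estimates on $I_3$.} By \eqref{stress} and \eqref{hot}, $\bS-\bar\bS$ is the sum of a term with $L^2$ norm at most $C\cA^{1/2}$ and a term with $L^{4/3}$ norm at most $C\cA^{3/4}$. Hence
\[
|I_3|\le C\big(\sqrt{\cA\cN}+\cA^{3/4}\cN^{1/4}\big)\le C\Xi .
\]

\noindent$\bullet$ \textbf{Estimates on $I_4$.} Put $\mathbf j=\rho^\flat\bu^\flat-\bar me_1$, $\mathbf n=\rho_1\bu^\flat+b\chi$, and $\Theta=\mathsf v\sqrt\cN+\sqrt\cA$. Then $\Theta^2\le C\Xi$, and
\[
\rho\bu-\bar me_1=\mathbf j+\mathbf n+\rho_2\bu^\flat+\rho_2\chi,\qquad\varphi_t=-\cT\mathbf j-\cT\mathbf n+\cB k .
\]
By \eqref{planar}, $\|\partial_xj_1\|_2+\|\mathbf n\|_2\le C\Theta$. Since $\cT\mathbf j=(j_1-\tilde j_1)e_1$, we get $\|\cT\mathbf j\|_{L^2\cap L^\infty}\le C\Theta$, and therefore
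\[
\|\varphi_t\|_q\le C(\Theta+\mathsf v\cN^{1/q}),\qquad2\le q\le6 .
\]
For the pairing with $\mathbf j$ we move a derivative onto $j_1$:
\[
\int\mathbf j\cdot\varphi_t=-\ell^2\int\partial_xj_1\,\partial_x\tilde j_1-\int\cT\mathbf j\cdot\mathbf n+\ell^2\int\partial_xj_1\,\tilde k .
\]
This is at most $C\Theta^2$ in absolute value. The pairings with $\mathbf n$, $\rho_2\bu^\flat$ and $\rho_2\chi$ are estimated with $q=2$, $5/2$ and $30/7$. They are bounded by
\[
C\Theta^2,\qquad C\mathsf v\cN^{3/5}(\Theta+\mathsf v\cN^{2/5}),\qquad C\cN^{3/5}\sqrt\cA\,(1+\Theta),
\]
respectively. Thus $|I_4|\le C\Xi$.

We have shown that $c\cN\le\dot\cK+C\Xi$. Young's inequality and the smallness of $\delta$ complete the proof.
\end{proof}

\begin{proof}[Proof in case {\rm(I)}]
The bilinear form associated with $\cQ$ is
\[
\cQ(k,k')=\int k\,(k'-\tilde k')=\frac12\iint\varrho(x-x')\,\Delta k\,\Delta k'\,dx\,dx',\qquad\Delta k=k(x)-k(x').
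\]
Recall that $\Phi=(\phi,\psi,\vartheta)$ with $\phi=\rho-\bar\rho$, and that $\cQ(\vartheta)\le C\cA$. For a function $F$ of the state, write $[F]=F(U)-F(\bar U)$. Let $P_\circ=(\rho_\circ,0,\theta_\circ)$ and $F^\circ(\Phi)=F(P_\circ+\Phi)-F(P_\circ)$. Then
\[
\big|\Delta([F]-F^\circ(\Phi))\big|\le C_0\delta|\Delta\Phi|+C_0|\Delta\bar U||\Phi(x)|,
\]
and so
\begin{equation}\label{freeze}
\cQ\big([F]-F^\circ(\Phi)\big)\le C_0\delta^2\cQ(\Phi)+C\cA .
\end{equation}

Put $\pi=\rho u^2+p$ and $\varsigma=s_\circ-s$. Up to components of $\br$, the equations read
\[
[\rho]_t+[m]_x=0,\qquad[m]_t+[\pi]_x=0,\qquad[\rho\varsigma]_t+\big([m\varsigma]+\kappa\xi_x\big)_x=-(\sigma-\bar\sigma),
\]
where $\sigma-\bar\sigma=\sigma_d+\kappa\xi_x^2+O(h|\xi_x|)$. The functionals $\cK_1=\int[m]\,\cB[\rho]$ and $\cK_2=\int[m]\,\cB[\rho\varsigma]$ are bounded by $C$. The operator $\cB$ is antisymmetric, and $\|\cB[m]\|_\infty\le C$. Hence, up to terms bounded by $C(\sqrt{\cA\cF}+\cA)$,
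\begin{equation}\label{K12}
\dot\cK_1=\cQ([\pi],[\rho])-\cQ([m]),\qquad\dot\cK_2=\cQ([\pi],[\rho\varsigma])-\cQ([m],[m\varsigma]).
\end{equation}
By \eqref{freeze} and the Cauchy--Schwarz inequality, the first identity gives
\begin{equation}\label{K1}
-\dot\cK_1\ge c_0\cQ(\psi)-C_0\cQ(\phi)-C(\sqrt{\cA\cF}+\cA).
\end{equation}

In the second identity we use \eqref{freeze} to replace each $[F]$ by $F^\circ(\Phi)$. The integrand of the double integral becomes $J(P_\circ+\Phi(x),P_\circ+\Phi(x'))$, where
\[
J(P,P')=\Delta\pi\,\Delta(\rho\varsigma)-\Delta m\,\Delta(m\varsigma)
\]
and $\Delta$ is the difference between the states $P$ and $P'$. When $P'=P_\circ$, the kinetic terms cancel:
\[
J(P,P_\circ)=(\rho u^2+p-p_\circ)\rho\varsigma-\rho^2u^2\varsigma=\rho\,(p-p_\circ)(s_\circ-s).
\]
For $\theta=\theta_\circ$ this equals $R^2\theta_\circ\rho(\rho-\rho_\circ)\log(\rho/\rho_\circ)$. Hence, on the whole compact range of states,
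\[
J(P,P_\circ)\ge c_0|\rho-\rho_\circ|^2-C_0|\theta-\theta_\circ|^2 .
\]
Translating both arguments of $J$ by a small vector $\mathbf d$ changes it by $O(|\mathbf d||P-P'|^2)$. So, if one of the points $x,x'$ lies outside $\mathcal O=\{|\Phi|>\sqrt\eps\}$, the integrand is at least
\[
c_0|\Delta\phi|^2-C_0|\Delta\vartheta|^2-C_0\sqrt\eps\,|\Delta\Phi|^2 .
\]
On $\mathcal O\times\mathcal O$ the integrand is $O(|\Delta\Phi|^2)$. We have $|\mathcal O|\le C_0M/\eps=C_0\eps\ell$. Writing $\Phi=(\Phi-\tilde\Phi)+\tilde\Phi$ and using $|\Delta\tilde\Phi|^2\le|x-x'|\,\|\tilde\Phi_x\|_2^2$, we obtain
\[
\iint_{\mathcal O\times\mathcal O}\varrho(x-x')|\Delta\Phi|^2\le C_0\frac{|\mathcal O|}\ell\|\Phi-\tilde\Phi\|_2^2+C_0|\mathcal O|^2\|\tilde\Phi_x\|_2^2\le C_0\eps\,\cQ(\Phi).
\]
Therefore
\[
\dot\cK_2\ge c_0\cQ(\phi)-C_0\sqrt\eps\,\cN-C(\sqrt{\cA\cF}+\cA).
\]
Add a small multiple of \eqref{K1}, take $\eps$ small, and integrate in time.
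\end{proof}

\section{Relative entropy estimates}\label{sec5}

\subsection{Relative entropy method}

For $i=1,3$, put
\[
\cJ_i=-\int_\R\bar HU^i_x\cdot f(\hat U|\bar U).
\]

\begin{lemma}\label{rel}
There is a constant $C_1$, independent of $K,\eps,M$, such that
\[
\frac{d}{dt}\cE^*\le-(1-\eps)\cD-\frac\cX K+\cJ_1+\cJ_3+C_1\cG_2+\Err .
\]
\end{lemma}

\begin{proof}
By \eqref{res} and the symmetry of $Hf'$,
\[
\bar W_t=-f'(\bar U)^T\bar W_x+\bar H(\bar G_x+\bar\sigma e_S+\br).
\]
Inserting this into \eqref{Estar}, we get
\begin{align*}
\frac d{dt}\cE^*={}&\int\big[\bar W_x\cdot G-\bar\theta\sigma-\bar H(U-\bar U)\cdot(\bar G_x+\bar\sigma e_S)\big]\\
&-\int\big[\bar W_x\cdot f(U|\bar U)+\bar H(U-\bar U)\cdot\br\big]=:L_1+L_2 .
\end{align*}

\noindent$\bullet$ \textbf{Estimates on $L_1$.} The last two components of $\bar H(U-\bar U)$ are $\rho\psi_1/\bar\rho$ and the linearization of $\theta$ at $\bar U$. They differ from $\psi_1$ and $\vartheta$ by $O(\eta(U|\bar U)+\psi_1^2)$. By \eqref{int2}, \eqref{split} and Lemma \ref{static}, replacing them by $\psi_1$ and $\vartheta$ costs at most $C_0\cG_2+\Err$. After an integration by parts, $L_1$ becomes $-\int\mathcal I$, where
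\[
\mathcal I=\bar\theta\sigma+\vartheta\bar\sigma-\bS:\nabla(\bar ue_1)-\bar\bS:\nabla\psi-\kappa\nabla\log\theta\cdot\nabla\bar\theta-\bar\kappa\nabla\log\bar\theta\cdot\nabla\vartheta .
\]
Expanding the definitions of $\bB$ and $\xi$, one finds
\begin{align*}
\mathcal I={}&\bar\theta\Big(\frac\mu\theta|\bB|_0^2+\kappa|\nabla\xi|^2+\sigma_d\Big)\\
&+(\mu-\bar\mu)\,\bS_0(\bB):\nabla(\bar ue_1)+(\bar\theta\kappa-\theta\bar\kappa)\nabla\log\bar\theta\cdot\nabla\xi .
\end{align*}
In case (I) the viscous terms are absent. By \eqref{growth}, both $\frac\theta\mu|\mu-\bar\mu|^2$ and $\kappa^{-1}|\bar\theta\kappa-\theta\bar\kappa|^2$ are $O(\eta(U|\bar U))$. Young's inequality and \eqref{errs} give
\[
L_1\le-(1-\eps)\cD+C_0\cG_2+\Err .
\]

\noindent$\bullet$ \textbf{Estimates on $L_2$.} We have
\[
f(U|\bar U)-f(\hat U|\bar U)=f(U|\hat U)+\big(f'(\hat U)-f'(\bar U)\big)(U-\hat U).
\]
By Lemma \ref{static}, \eqref{pair} and \eqref{errs}, we may replace $U$ by $\hat U$ in $L_2$ at the cost of $\Err$. Now insert \eqref{rform}. By \eqref{shifts}, the shift terms give exactly $-\cX/K$. The terms $\br_1$, $h_2\br_2$ and $\br_3$ give at most $C_0\cG_2+\Err$. Since $\bar W_x=\bar H(U^1_x+U^3_x+\tilde\rho\,\cC_z)$, there remain $\cJ_1+\cJ_3$ and
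\[
\cJ_2=\int_\R\bar H\cC_z\cdot\big(V_mV-\tilde\rho\,f(\hat U|\bar U)\big).
\]
For $\mathbf d=\cC_z$, we have $d\theta=O(h_2)$, while $dp$ and $du$ are $O(g_2+h_2|\bar U-U^2|)$. By \eqref{relf}, \eqref{Hd} and \eqref{int1},
\[
\cJ_2\le\int_\R d\theta\,(\hat S-\hat\rho\bar s)\big(V_m-\tilde\rho(\hat u-\bar u)\big)+C_0\cG_2+\Err .
\]
The last bracket equals $(\hat\rho-\tilde\rho)(\hat u-\bar u)+V_\rho\bar u$; this is the cancellation provided by the mass coordinate. Since $|\hat\rho-\tilde\rho|\le Ch$ and $|\bar u|\le C_0(h_2+|\bar U-U^2|)$, the integral is $\Err$.
\end{proof}

\subsection{Leading order estimates}

\begin{lemma}\label{lead}
If $K$ is large and then $\eps$ is small, then
\[
\cJ_1+\cJ_3+C_1\cG_2-\frac34\cD-\frac\cX{2K}\le-c_0\cG+C_0\cG^\perp+\Err .
\]
\end{lemma}

\begin{proof}
By \eqref{Vsmall} and Taylor's formula,
\[
\bar H\big(r_i+O(\delta)\big)\cdot f(\hat U|\bar U)=\tfrac12\Gamma_i\omega_i^2+O\Big(|V|\sum_{k\ne i}|\omega_k|+\eps|V|^2\Big).
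\]
Hence
\begin{equation}\label{Ji}
\cJ_i\le\pm\frac{\Gamma_i}2\int_\R h_i\omega_i^2+C_0\sqrt{\cG_i\cG_i^\perp}+C_0\eps\cG_i,
\end{equation}
with the sign $+$ for a shock and $-$ for a rarefaction. For a rarefaction this already gives $\cJ_i\le-c_0\cG_i+C_0\cG_i^\perp$.

\noindent$\bullet$ \textbf{Estimates on $\cD$.} Put $\Psi=(\sqrt\nu\,\tilde\psi_1,\ \sqrt{\theta_\circ\kappa_\circ}\,\tilde\xi)$. In case (V), the Cauchy--Schwarz inequality gives
\[
|\tilde\bB|_0^2\le\Big(\varrho*\Big\langle\frac{\bar\theta\mu}\theta|\bB|_0^2\Big\rangle\Big)\Big(\varrho*\Big\langle\frac\theta{\bar\theta\mu}\Big\rangle\Big).
\]
The function $\theta/\mu$ is bounded and $\varrho*\langle|\vartheta|\rangle\le C_0\eps$, so the last factor is at most $(1+C_0\eps)/\mu_\circ$. Moreover $\tilde\bB$ equals $\tilde\psi_x\otimes e_1$, up to a term whose squared $L^2$ norm is $\Err$, and $|\tilde\psi_x\otimes e_1|_0^2\ge(2+b_0)|\partial_x\tilde\psi_1|^2$. The same argument applies to $\tilde\xi_x$ in both cases. Therefore
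\begin{equation}\label{Dlow}
\cD\ge(1-C_0\eps)\int_\R|\Psi_x|^2-\Err .
\end{equation}
By Lemma \ref{static}(i),
\begin{equation}\label{Psi}
\Psi=\omega_i\mathbf b_i+O\Big(\sum_{k\ne i}|\omega_k|+\eps|V|\Big)+\mathbf k,\qquad\|\mathbf k\|_2^2\le C\cF .
\end{equation}
In particular $\|\Psi\|_\infty^2\le\|\Psi\|_2\|\Psi_x\|_2\le C(\sqrt\cF+\cF)$.

\noindent$\bullet$ \textbf{Shock waves.} Suppose the $1$-wave is a shock. We use only the half-line $x<0$, which leaves $x>0$ for a $3$-shock. Let $\Psi^-(x)=\Psi(\min(x,0))$. By \eqref{speeds},
\[
\int_\R h_1|\Psi-\Psi^-|^2\le C\delta_1e^{-c\delta_1t}(\sqrt\cF+\cF),
\]
which is $\Err$. Regard functions of $x$ as functions of $\alpha$. By \eqref{alpha} and \eqref{poincare},
\[
\int_{-\infty}^0|\Psi_x|^2=\int_0^1|\partial_\alpha\Psi^-|^2\alpha'\,d\alpha\ge(1-C_0\delta)\frac{\Gamma_1\delta_1}{\beta_1}\Var(\Psi^-).
\]
With \eqref{Psi} and $|\mathbf b_1|^2=\beta_1$, this gives
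\begin{equation}\label{half}
\int_{-\infty}^0|\Psi_x|^2\ge\frac9{10}\Gamma_1\delta_1\Var(\omega_1)-C_0\cG_1^\perp-C_0\eps\cG_1-\Err .
\end{equation}
By \eqref{shifts} and \eqref{alpha}, $\dot X_1=K\int_0^1(\omega_1+O(\delta|V|))\,d\alpha$. So for $K\ge4\Gamma_1$,
\begin{equation}\label{mean}
\frac{\delta_1\dot X_1^2}{2K}\ge\Gamma_1\delta_1\Big(\int_0^1\omega_1\,d\alpha\Big)^2-\Err .
\end{equation}
For small $\eps$ we have $\frac34(1-C_0\eps)\frac9{10}\ge\frac23$. Hence \eqref{Dlow}, \eqref{half} and \eqref{mean} provide the good term $-\frac23\Gamma_1\int h_1\omega_1^2$, against $\frac12\Gamma_1\int h_1\omega_1^2$ in \eqref{Ji}. Since $\int h_1\omega_1^2=\cG_1-\cG_1^\perp$, the total is at most $-c_0\cG_1+C_0\cG_1^\perp+\Err$. A $3$-shock is treated in the same way.

\noindent$\bullet$ \textbf{Contact wave.} Let $V^c=V(t,x_2)$, with components $\omega_j^c$. From $|V-V^c|^2\le C_0|x-x_2|\,\|V_x\|_2^2$ we get
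\[
\int_\R g_2=2\delta_2\tau^{-1/2},\qquad\int_\R g_2|V-V^c|^2\le C_0\delta_2\|V_x\|_2^2=\Err .
\]
Also $\int_\R\cC_z\,dx=\pm\delta_2(\rho_\circ^{-1}r_2+O(\eps))$. So \eqref{shifts} gives
\[
K^{-1}\sqrt\tau\,\dot Z=\mp\rho_\circ^{-1}\omega_2^c+O\big(\eps|V^c|+\tau^{1/4}\|V_x\|_2\big).
\]
Together with $\delta_2\tau^{-1/2}\big((\omega_1^c)^2+(\omega_3^c)^2\big)\le C_0\cG_2^\perp+\Err$, this yields
\[
\cG_2\le C_0K^{-2}\delta_2\sqrt\tau\,\dot Z^2+C_0\cG_2^\perp+\Err .
\]
Fix $K\ge4\max(\Gamma_1,\Gamma_3)$ so large that $(C_1+1)C_0K^{-2}\le1/(2K)$. The lemma follows.
\end{proof}

\subsection{Weighted estimates for the transversal modes}

\begin{lemma}\label{trans}
$\displaystyle\int_0^T\cG^\perp\,dt\le C_0K\eps\int_0^T\cG\,dt+\int_0^T\Err\,dt$.
\end{lemma}

\begin{proof}
\noindent$\bullet$ \textbf{The equation for $V$.} Subtract \eqref{res} from \eqref{avg} and convolve with $\varrho$. This gives
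\begin{equation}\label{Veq}
\mathcal L:=V_t+\big(f(\hat U)-f(\bar U)\big)_x=\mathbf k_x+\widetilde{\sigma-\bar\sigma}\,e_S-\tilde\br,
\end{equation}
where
\[
\mathbf k=\widetilde{G-\bar G}-\widetilde{f(U)-f(\hat U)}+(1-\varrho\,*)\big(f(\hat U)-f(\bar U)\big).
\]
By Lemma \ref{static}, $\mathbf k$ is negligible.

Let $a$ be one of the weights $a_1$, $a_3$, or $a_2=\int_{-\infty}^xg_2$. Then $0\le a\le C_0\delta$ and $|a_x|\le g$. We claim that
\begin{equation}\label{ah}
\int_\R ah|V|^2=\Err .
\end{equation}
The terms with $h_1$ and $h_3$ are at most $C\delta\cG$. For the term with $h_2$, use \eqref{int1} if $a=a_1$ or $a_3$, and use $a_2h_2\le C_0\delta g_2$ if $a=a_2$.

Next, let $\zeta$ satisfy
\[
|\zeta|\le C_0a|V|,\qquad|\zeta_x|\le C_0\big(a|V_x|+(|a_x|+ah)|V|\big).
\]
We claim that
\begin{equation}\label{test}
\int_\R\zeta\cdot\mathcal L=\Err .
\end{equation}
Indeed, $\|\zeta\|_{W^{1,\infty}}\le C\delta$ and $\|\zeta_x\|_2^2+\|h\zeta\|_2^2\le C\delta^2(\cF+\cG)$. So the first two terms on the right of \eqref{Veq} are handled by \eqref{pair} and Lemma \ref{static}(ii). In \eqref{rform}, the shift terms contribute at most $C\delta\sqrt{\cX\cG}$. The term $V_m\cC_z$ is treated as in \eqref{ah}. The terms $\br_1,h_2\br_2,\br_3$ are covered by \eqref{errs}.

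\noindent$\bullet$ \textbf{Acoustic waves.} Let $q=(E+p)u$ be the energy flux, and let
\[
q(\hat U|\bar U)=q(\hat U)-q(\bar U)-\bar W\cdot\big(f(\hat U)-f(\bar U)\big).
\]
Since $\nabla q=Wf'$,
\[
\eta(\hat U|\bar U)_t+q(\hat U|\bar U)_x=\big(W(\hat U)-\bar W\big)\cdot\mathcal L+O(h|V|^2).
\]
The weight $a_1$ satisfies $\partial_ta_1+\lambda\,\partial_xa_1=0$, where $\lambda=\Lambda_1+\dot X_1$ for a shock and $\lambda=w$ for a rarefaction. In both cases $|\lambda-\lambda_1(U_\circ)|\le C_0K\eps$. By \eqref{ah} and \eqref{test},
\[
\frac d{dt}\int_\R a_1\eta(\hat U|\bar U)+\int_\R h_1\big(q(\hat U|\bar U)-\lambda\eta(\hat U|\bar U)\big)=\Err .
\]
The bracket equals
\[
\frac12\sum_k(\lambda_k-\lambda_1)(U_\circ)\,\omega_k^2+O(K\eps|V|^2),
\]
and $\lambda_k-\lambda_1>0$ for $k=2,3$. The differentiated integral is at most $C\delta$. Integration in time gives the claim for $\cG_1^\perp$. The weight $a_3$ gives the claim for $\cG_3^\perp$.

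\noindent$\bullet$ \textbf{Contact wave.} For $k=1,3$, let $l_k(U)$ be a smooth left eigenvector of $f'(U)$ with $l_k(U_\circ)=H_\circ r_k$. Put $V_k=l_k(\bar U)\cdot V=\omega_k+O(\delta|V|)$. Then
\[
(V_k^2)_t+\big(\lambda_k(\bar U)V_k^2\big)_x=2V_k\,l_k(\bar U)\cdot\mathcal L+O\big(h|V|^2+|V|^2|V_x|\big).
\]
We have $a_2\le2\delta\tau^{-1/2}$ and $\partial_ta_2=-\dot x_2g_2+O(\delta\tau^{-3/2})$. The cubic term satisfies
\[
\int_\R a_2|V|^2|V_x|\le C\delta\tau^{-1/2}\cF^{3/4}\le C\delta(\cF+\tau^{-2}).
\]
Hence
\[
\frac d{dt}\int_\R a_2V_k^2-\int_\R g_2\big(\lambda_k(\bar U)-\dot x_2\big)V_k^2=\Err .
\]
By \eqref{speeds}, the factor $\lambda_k(\bar U)-\dot x_2$ has a fixed sign and is bounded away from zero. Integration in time gives the claim for $\cG_2^\perp$.
\end{proof}

\section{Proof of Proposition \ref{prop} and bootstrap argument}\label{sec6}

\subsection{Proof of Proposition \ref{prop}}

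Fix $K$ as in Lemma \ref{lead}. Then fix $\eps$ so small that all the preceding lemmas hold, and that the term $C_0K\eps\int\cG$ from Lemma \ref{trans} is absorbed by the term $-c_0\cG$ of Lemma \ref{lead}. These choices do not depend on $M$. Lemmas \ref{rel}, \ref{lead} and \ref{trans} give
\begin{equation}\label{close1}
\cE^*(T)+c\int_0^T(\cD+\cG+\cX)\le\cE(0)+C\delta^{1/2}\Big(1+\int_0^T(\cF+\cG+\cX)\Big).
\end{equation}
All the integrals are finite. By Lemma \ref{KS} and $\cA=\cD+\Err$, we have for small $\delta$
\begin{equation}\label{close2}
\int_0^T\cF\le C+C\int_0^T(\cD+\cG+\cX).
\end{equation}
Insert \eqref{close2} into \eqref{close1} and take $\delta$ small. Then
\[
\cE^*(T)+\frac c2\int_0^T(\cD+\cG+\cX)\le\cE(0)+1 .
\]
The function $\cE^*$ is right continuous and dominates $\cE$ almost everywhere, so $\cE^*(T)\ge0$. With \eqref{close2}, this proves the proposition. \qed

\subsection{Bootstrap argument}\label{secboot}

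Suppose \eqref{data} holds and $M\ge E_0$. Then $\tilde\rho(0,\cdot)\simeq\rho_\circ$, and therefore $\|\bar U(0)-U^R\|_2^2\le C_0\delta$. By \eqref{eta2}, $\cE(0)\le C_0(E_0+1)$, with $C_0\ge1$ independent of $M$. Fix $M=C_0(E_0+1)+2$, and take $\delta$ as in Proposition \ref{prop}.

Let $T^*$ be the supremum of the times $t$ such that $\cE^*\le M$ on $[0,t]$. Since $\cE^*(0)\le M-2$ and $\cE^*$ has no upward jumps, $T^*>0$. On $[0,T^*)$, Proposition \ref{prop} gives $\cE^*\le M-1$. If $T^*$ were smaller than the time of existence, the absence of upward jumps would give $\cE^*\le M$ beyond $T^*$, which is a contradiction. Thus \eqref{apriori} holds for all times, as was used in Section \ref{sec3}. This completes the proof of Theorems \ref{thmV} and \ref{thmI}. \qed

\subsection{A remark on existence}\label{secex}

We indicate how global weak solutions are obtained in case (V) for the laws of Remark \ref{laws} with $p_R''>0$. This is only an outline, and it is not used above. The existence and compactness theory of \cite[Chapter 3]{FN} is written for $p_R=a\theta^4$; it uses the growth of $p_R$ and the strict monotonicity of $p_R'$.

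Extend a reference profile $L$-periodically in $x$, returning from $U_+$ to $U_-$ with slope $O(1/L)$, and solve the periodic problem. Conservation of the total energy gives \eqref{energy} for the extended profile. The return zone contributes terms with a factor $O(L^{-1/2})$. The other terms are bounded by half of the entropy production plus an increasing function of the relative energy. This gives bounds independent of $L$ on a time interval whose length depends only on the initial relative energy and on the $L^1\cap L^\infty$ norm of the derivative of the profile. Letting $L\to\infty$, as in the invading-domain argument of \cite{JJN}, yields a local weak solution. By \eqref{main1}, the construction can be restarted relative to $\bar U$ with a fixed time step, and the solution extends to all times.

\end{document}
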